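\documentclass{amsart}

\usepackage{amssymb,amsmath,amsthm}

\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\F{\mathbb{F}}
\def\S{\mathbb{S}}
\def\B{\mathbb{B}}
\def\Lbd{\Lambda}
\def\hc{h_{\mathrm{c}}}
\def\eps{\varepsilon}
\def\PGL{\mathrm{PGL}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{introthm}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{problem}[theorem]{Problem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem*{remark*}{Remark}

\begin{document}

\title[Critical exponent and surface subgroups]
{The critical exponent and the surface subgroups of a Kleinian group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a Kleinian group acting on $(n+1)$-dimensional hyperbolic space
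contains a convex cocompact closed surface group whenever its critical exponent
is at least $n/2+Cn^{15/16}$, where $C$ is an absolute constant. The group may
have infinite covolume and need not be finitely generated. The leading term
$n/2$ is optimal. It follows that the largest critical exponent of a free
Kleinian group is asymptotic to $n/2$, and that for a group of the first kind
without surface subgroups the critical exponent falls short of the convex core
entropy by at least $n/2-o(n)$.
\end{abstract}

\maketitle

\section{Introduction and statement of results}

This paper is about what the size of the critical exponent says about the
structure of a Kleinian group. For a non-elementary Kleinian group $G$ acting on
$\B^{n+1}$, the critical exponent, the Hausdorff dimension of the limit set and
the convex core entropy satisfy
$$
\delta\leq\dim_H\leq\hc\leq n .
$$
Falk and Matsuzaki \cite{fm} identified $\hc$ with the upper box-counting
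dimension of the limit set, and asked which groups have a gap between these
invariants. The gaps they find come from non-amenability, either of a covering
group or of a pants decomposition. We show that in high dimensions a large gap
is forced by the abstract group alone, unless that group contains the
fundamental group of a closed surface.

By a \emph{surface group} we always mean the fundamental group of a closed
orientable surface of genus at least two. Our main result is the following; it
is Theorem~\ref{main} below.

\begin{introthm}\label{A}
There is an absolute constant $C_0$ such that every Kleinian group acting on
$\B^{n+1}$ with
$$
\delta\geq\frac n2+C_0\,n^{15/16}
$$
contains a convex cocompact surface group.
\end{introthm}

Nothing is assumed about finite generation, torsion, cusps or injectivity
radius. On the other hand, our constant $C_0$ is very large, so the theorem has
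content only in high dimensions. Some restriction on the dimension is necessary,
since for $n=1,2$ there are free groups with $\delta=n$.

Surface subgroups of cocompact lattices were constructed by Kahn and Markovic
\cite{km} in dimension three, by Hamenst\"adt \cite{ham} in all odd dimensions,
and by Kahn and Rao \cite{kr} in even dimensions. For non-uniform lattices see
\cite{kw} in dimension three and \cite{ez} in the arithmetic case. The method of
Kahn and Markovic uses exponential mixing of the frame flow to show that pairs
of pants are evenly distributed around each closed geodesic. In infinite volume
one cannot expect such equidistribution, because the available directions are
confined to a fractal. To our knowledge, no lower bound on the critical exponent
was previously known to produce a surface subgroup.

The threshold in Theorem~\ref{A} is correct to first order, and this solves
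several extremal problems asymptotically (Theorem~\ref{sharp}).

\begin{introthm}\label{B}
Let $s(n)$ be the supremum of $\delta$ over any one of the following classes of
Kleinian groups acting on $\B^{n+1}$: groups without convex cocompact surface
subgroups, free groups, groups with totally disconnected limit set, or convex
cocompact Schottky groups. Then
$$
\frac n2\leq s(n)\leq\frac n2+C_0\,n^{15/16}.
$$
\end{introthm}

For classical Schottky groups, a bound $\delta\leq c(n)<n$ was proved by Phillips
and Sarnak \cite{ps} for $n\geq3$ and by Doyle \cite{doy} for $n=2$. Using
$L^2$-Betti numbers, Bowen \cite{bow} obtained a non-explicit bound of this kind
for all free groups when the dimension $n+1\geq4$ is even. He asked, in terms of
Cheeger constants, about odd dimensions and about the behaviour as
$n\to\infty$. Theorem~\ref{B} gives a gap in all large dimensions, and determines
its asymptotic size.

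We also obtain the following statements on the dimension gap and on normal
subgroups (Corollaries~\ref{gap} and~\ref{normal}).

\begin{introthm}\label{C}
A Kleinian group of the first kind without surface subgroups satisfies
$$
\hc-\delta=\dim_H-\delta>\frac n2-C_0\,n^{15/16}.
$$
If $n$ is large, then every normal subgroup with amenable quotient of a lattice,
uniform or not, contains a convex cocompact surface group.
\end{introthm}

The proof of Theorem~\ref{A} has two independent parts. In
Section~\ref{graphs} we use the bottom of the spectrum, and concentration of
measure, to find a $G$-invariant reversible random walk on finitely many orbits
with two properties. A new step almost always moves away from any given point.
Moreover, if the middle vertex of a two-step path is sampled again, then it is
almost never much closer to the given point than the two ends are on average.
This is where $\delta>n/2$ is used.

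In Sections~\ref{layered}--\ref{closing} we show that any such walk produces a
surface subgroup. We let a large system of closed random walk paths evolve by
reconnecting strands and resampling vertices. It sweeps out a surface whose
developing map makes linear progress, with high probability, at one large scale.
The evolution is a reversible Markov chain with finitely many states, and this
allows us to close the surface up. No mixing estimate is needed, and the surfaces
are not claimed to be nearly Fuchsian.

The plan of gluing pieces with matching boundaries, and deducing injectivity from
a local estimate, is that of \cite{km}. Ribbon graphs were used to find surface
subgroups in a probabilistic setting by Calegari and Walker \cite{cw}. Our way of
excluding short loops is taken from the work of Gamburd, Hoory, Shahshahani,
Shalev and Vir\'ag \cite{ghssv} on random Cayley graphs.

\section{Preliminaries}

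A \emph{Kleinian group} $G$ is a discrete group of orientation preserving
isometries of hyperbolic space $(\B^{n+1},d)$. Its \emph{critical exponent}
$\delta(G)\leq n$ is the abscissa of convergence of
$\sum_{\gamma\in G}e^{-s\,d(x,\gamma x)}$. It is \emph{of the first kind} if its
limit set $\Lbd(G)$ is all of $\S^n$; in that case $\dim_H=\hc=n$. A finitely
generated Kleinian group is \emph{convex cocompact} if and only if its orbit maps
are quasi-isometric embeddings. The limit set of a convex cocompact surface group
is a Jordan curve.

Let $\lambda_0(G)$ be the bottom of the spectrum of the Laplacian on
$L^2(\B^{n+1}/G)$. The critical exponent enters our argument only through the
following theorem.

\begin{theorem}[Elstrodt, Patterson, Sullivan \cite{sul87}]\label{eps}
If $\delta(G)\geq n/2$, then $\lambda_0(G)=\delta(G)(n-\delta(G))$.
\end{theorem}

For $o,x\in\B^{n+1}$, the \emph{height} of $x$ above $o$ is
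$$
h_o(x)=\log\cosh d(o,x).
$$
The function $h_o$ is $1$-Lipschitz and $0\leq h_o(x)\leq d(o,x)$. In the
hyperboloid model $\cosh d(o,x)=-\langle o,x\rangle$ is linear in each variable.

We shall use the following elementary estimate. Suppose that $M$ events are
revealed one after another, and that each has conditional probability at most
$p\leq1$ given the past. A union bound over subsets gives
\begin{equation}\label{union}
\Pr(\text{at least $j$ of the events occur})\leq2^Mp^{\,j}.
\end{equation}

\section{The critical exponent and repelling graphs}\label{graphs}

A \emph{$G$-graph} of mesh $\ell$ consists of a non-empty set $V\subset\B^{n+1}$,
on which $G$ acts freely with finitely many orbits, and a symmetric $G$-invariant
function $w\colon V\times V\to\{0,1,2,\dots\}$. We require that $w(x,a)=0$ when
$d(x,a)>\ell$, and that $\deg x=\sum_aw(x,a)$ is positive for every $x$. The
associated random walk is $P(x,a)=w(x,a)/\deg x$. If $a$ and $b$ have a common
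neighbour, the \emph{bridge measure} $P_{a,b}$ is the probability measure on $V$
with $P_{a,b}(x)$ proportional to $w(a,x)w(x,b)/\deg x$.

\begin{definition}\label{repelling}
Let $0<g\leq\ell$ and $\eta>0$. A pair $(a,b)$ with a common neighbour is
\emph{wide} if, for every $o\in\B^{n+1}$,
$$
P_{a,b}\Bigl\{x:h_o(x)<\frac{h_o(a)+h_o(b)}2-\frac g{10}\Bigr\}\leq\eta .
$$
A $G$-graph of mesh $\ell$ is \emph{$(\ell,g,\eta)$-repelling} if
\begin{itemize}
\item[(R1)] $P(x,\{a:h_o(a)<h_o(x)+g\})\leq\eta$ for all $x\in V$ and
$o\in\B^{n+1}$;
\item[(R2)] $P(x,\{b:(a,b)\text{ is not wide}\})\leq\eta$ whenever $w(x,a)>0$.
\end{itemize}
\end{definition}

\begin{remark*}
A tree of large valency may well satisfy (R1). It cannot satisfy (R2), since its
bridge measures between distinct points are point masses.
\end{remark*}

For the rest of this section assume that $\delta(G)\geq(\frac12+\eps)n$, where
$\eps=C_0n^{-1/16}$, and put
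\begin{equation}\label{parameters}
r=c_0\eps^2,\quad\kappa=\frac n{r^2},\quad\ell=2r,\quad g=\frac{\eps^2r^2}2,\quad
\eta=\exp\Bigl(-\frac{\eps^4r^2n}{2000}\Bigr).
\end{equation}
We first choose the absolute constant $c_0>0$ small, and then $C_0$ large. The
constants implied by $O(\cdot)$ are absolute and depend on neither. Since
$\eps\leq1/2$, we have $n\geq(2C_0)^{16}$, so $n$ is as large as we wish. We may
also assume that $nr^6\geq1$ and $\eta\leq n^{-20}$.

For $\kappa'\geq\kappa$, let $\mu_{x,\kappa'}$ be the probability measure on
$\B^{n+1}$ with density proportional to $e^{-\kappa'\cosh d(x,y)}$. Let $q(x,y)$
be the density of $\mu_{x,\kappa}$; it is symmetric in $x$ and $y$. In upper
half-space coordinates with $x=(0,1)$ and $y=(\xi,e^u)$ we have
$$
\cosh d(x,y)=\cosh u+\tfrac12|\xi|^2e^{-u},
$$
and the volume element is $e^{-nu}d\xi\,du$. So under $\mu_{x,\kappa'}$ the
variable $u$ has density proportional to $\exp(-nu/2-\kappa'\cosh u)$, and
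$\kappa'|\xi|^2e^{-u}$ has the distribution $\chi^2_n$. Set
$$
M(\theta,\kappa')=\int e^{\theta u}\,d\mu_{x,\kappa'}
=\frac{I(n/2-\theta)}{I(n/2)},\qquad
I(t)=\int_\R e^{tu-\kappa'\cosh u}\,du .
$$

\begin{lemma}\label{gauss}
There is an absolute constant $C_1$ such that the following hold for all points
$o,x,a,b$ and all $\kappa'\geq\kappa$.
\begin{enumerate}
\item If $|\theta-n/2|\leq n$, then
$\log M(\theta,\kappa')=-\theta(n-\theta)/(2\kappa')+O(nr^6)$.
\item If $\theta\geq0$, then
$\int e^{-\theta(h_o(y)-h_o(x))}\,d\mu_{x,\kappa'}(y)\leq M(\theta,\kappa')$.
\item If $d(x,a)\leq2r$, then
$$
\mu_{x,\kappa}\{y:\cosh d(a,y)>\cosh d(a,x)+r^2/2+C_1r^3\}\leq3e^{-nr^2}.
$$
\item If $\cosh d(a,b)\leq1+r^2+4C_1r^3$, then the probability measure with
density proportional to $q(a,y)q(y,b)$ gives mass at most $\eta^3$ to
$$
\{y:h_o(y)<\tfrac12(h_o(a)+h_o(b))-g/11\}.
$$
\end{enumerate}
\end{lemma}

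\begin{proof}
(1) Let $|t|\leq n$. Bound $I(t)$ from above using $\cosh u\geq1+u^2/2$. Bound it
from below by integrating over $|u-t/\kappa'|\leq\kappa'^{-1/2}$, where
$\cosh u\leq1+u^2/2+u^4$. This gives
$$
\log I(t)=-\kappa'-\tfrac12\log\kappa'+\frac{t^2}{2\kappa'}+O(1+n^4/\kappa^3),
$$
and $n^4/\kappa^3=nr^6\geq1$.

(2) In the hyperboloid model, $o/\cosh d(o,x)$ is a convex combination of two
null vectors $x\pm v$, where $v$ is a unit tangent vector at $x$. Each function
$y\mapsto-\langle x\pm v,y\rangle$ equals $e^{-u}$ in suitable coordinates as
above. Now use the convexity of $t\mapsto t^{-\theta}$.

(3) By (1) we have $M(\pm n/2,\kappa)\leq e^{nr^2}$, so $|u|>4r^2$ has
probability at most $2e^{-nr^2}$. The standard bound
$\Pr(\chi_n^2\geq n+2\sqrt{nt}+2t)\leq e^{-t}$ shows that
$|\xi|^2e^{-u}>r^2(1+4r)$ has probability at most $e^{-nr^2}$. Choose the
coordinates so that $a=(0,e^\rho)$, with $\rho=d(x,a)$. Outside the two
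exceptional events,
$$
\cosh d(a,y)=\cosh(u-\rho)+\tfrac12|\xi|^2e^{-u-\rho}\leq\cosh\rho+r^2/2+O(r^3).
$$

(4) Let $z$ be the midpoint of $a$ and $b$, so that $a+b=2cz$ with
$c=\cosh(d(a,b)/2)\leq1+r^2/4+O(r^3)$. The measure in question is
$\mu_{z,2c\kappa}$. Write $\bar h=\frac12(h_o(a)+h_o(b))$. The inequality of
arithmetic and geometric means gives $h_o(z)\geq\bar h-\log c$. By (1) and (2),
for $0\leq\theta\leq n$,
\begin{align*}
\log\int e^{-\theta(h_o-\bar h)}\,d\mu_{z,2c\kappa}
&\leq\frac{\theta r^2}4-\frac{\theta(n-\theta)r^2}{4n}+O(\theta r^3+nr^6)\\
&=\frac{\theta^2r^2}{4n}+O(\theta r^3+nr^6).
\end{align*}
Markov's inequality with $\theta=\eps^2n/11$ bounds the mass by
$\exp\bigl(-(\frac1{484}-O(c_0))\eps^4r^2n\bigr)$, which is at most $\eta^3$.
\end{proof}

Let $Q$ be the self-adjoint operator $Qf(x)=\int q(x,y)f(y)\,dy$ on
$L^2(\B^{n+1}/G)$. Put $\Theta=\|Q\|$ and $M_0=M(n/2,\kappa)$. As its kernel is
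radial, $Q$ is a function of the Laplacian, with value $M(\theta,\kappa)$ at the
spectral point $\theta(n-\theta)$. For real $\theta$ this value is positive and
increases with $|\theta-n/2|$. For $\theta\in n/2+i\R$ its modulus is at most
$M_0$. Hence $Q+M_0\geq0$, and Theorem~\ref{eps} and Lemma~\ref{gauss}(1) give
\begin{equation}\label{norm}
\Theta\geq M(\tfrac n2+\eps n,\kappa)\geq e^{\eps^2r^2n/3}M_0,\qquad
M_0\geq e^{-nr^2/4}.
\end{equation}

For a $G$-invariant measurable set $A$, let $|A|$ be the volume of $A/G$.

\begin{lemma}\label{set}
There is a $G$-invariant measurable set $A$ such that $A/G$ is relatively
compact, $|A|>0$, and $\langle Q1_A,1_A\rangle\geq\Theta|A|/(200n)$.
\end{lemma}

\begin{proof}
Take $f\geq0$ with compact support modulo $G$, with $\|f\|=1$ and
$\langle Qf,f\rangle\geq\Theta/2$. For $j\in\Z$ let $f_j$ be the restriction of
$f$ to $A_j=\{e^j\leq f<e^{j+1}\}$. If $x\in A_i$, $y\in A_j$ and $|i-j|>n$, then
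$f(x)f(y)\leq e^{-n}(f(x)^2+f(y)^2)$. So the terms $\langle Qf_i,f_j\rangle$ with
$|i-j|>n$ add up to at most $2e^{-n}\leq\Theta/4$. To the other terms we apply
the Cauchy--Schwarz inequality for $Q+M_0$, and obtain
$$
\Theta/4\leq(2n+1)\Bigl(M_0+\sum_j\langle Qf_j,f_j\rangle\Bigr).
$$
By \eqref{norm}, $M_0\leq\Theta/(24n)$. Hence some $f_j\neq0$ satisfies
$\langle Qf_j,f_j\rangle\geq\Theta\|f_j\|^2/(24n)$. Take $A=A_j$, and note that
$24e^2<200$.
\end{proof}

We now discretise $A$ and prune it, so that bounds which hold on average hold
everywhere.

\begin{proposition}\label{graph}
With the parameters \eqref{parameters}, there is an $(\ell,g,\eta)$-repelling
$G$-graph.
\end{proposition}

\begin{proof}
Up to a null set, partition $A$ into cells of positive volume and very small
diameter, permuted freely by $G$ with finitely many orbits. Choose one point in
each cell, equivariantly, and let $\nu(x)$ be the volume of the cell of $x$. Let
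$q_2(a,b)=\int q(a,y)q(y,b)\,dy$. We take the cells so small that, for points at
distance at most $5r$, moving the points within their cells changes $q$ and $q_2$
by a factor of at most $1.1$. Further smallness conditions on the diameter will
be evident below.

Start with the set of ordered pairs $(x,a)$ of chosen points for which
$$
\cosh d(x,a)\leq1+r^2/2+2C_1r^3,
$$
and give such a pair the weight $w(x,a)=q(x,a)\nu(x)\nu(a)$. All total weights
are sums over $G$-orbits. By Lemma~\ref{set}, Lemma~\ref{gauss}(3) with $a=x$,
and \eqref{norm}, the total weight is at least $\Theta|A|/(1000n)$.

We shall delete pairs, always together with their reverses and their
$G$-translates. At any stage write $x\sim a$ if $(x,a)$ is still present, and put
$$
D(x)=\sum_{a\sim x}q(x,a)\nu(a),\qquad
D_2(a,b)=\sum_{a\sim x\sim b}q(a,x)q(x,b)\nu(x).
$$
Call $(a,b)$ \emph{thin} if $D_2(a,b)<\eta n^{-5}q_2(a,b)$. A thin pair stays
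thin. First delete all pairs at points with $D(x)>n^2\Theta$. Then apply the
following two rules for as long as possible.
\begin{itemize}
\item[(a)] If $0<D(x)<\Theta/n^2$, delete all pairs at $x$.
\item[(b)] If $x\sim a$, and the sum of $q(x,b)\nu(b)$ over those $b\sim x$ for
which $(a,b)$ is thin exceeds $\eta\Theta/n^3$, delete $(x,a)$.
\end{itemize}

Initially $\sum\nu(x)D(x)^2\leq2\|Q1_A\|^2\leq2\Theta^2|A|$, so the first deletion
removes weight at most $4\Theta|A|/n^2$. Rule (a) removes at most
$2\Theta|A|/n^2$ in total. For rule (b), give a triple $a\sim x\sim b$ the weight
$q(a,x)q(x,b)\nu(a)\nu(x)\nu(b)$. When (b) is applied, $w(x,a)$ is at most
$n^3/(\eta\Theta)$ times the weight of the triples $(a,x,b)$ with thin ends, and
these triples are destroyed. The triples which are ever present while their ends
are thin have total weight at most
$$
\eta n^{-5}\sum_{d(a,b)\leq4r}q_2(a,b)\nu(a)\nu(b)
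\leq2\eta n^{-5}\langle Q^21_A,1_A\rangle\leq2\eta n^{-5}\Theta^2|A| .
$$
So rule (b) removes at most $4\Theta|A|/n^2$, counting reverses. Since $n$ is
large, some pairs survive.

Let $V$ be the set of points with $D(x)>0$ at the end, and set $w=0$ except on the
surviving pairs. Then $\deg x=\nu(x)D(x)$ and
$\Theta/n^2\leq D(x)\leq n^2\Theta$ on $V$. In particular,
\begin{equation}\label{dom}
P(x,a)\leq2n^2\Theta^{-1}\mu_{x,\kappa}(\text{cell of }a).
\end{equation}
By Lemma~\ref{gauss}(2) with $\theta=n/2$ and by \eqref{norm}, the probability in
(R1) is at most
$$
4n^2e^{ng/2}M_0/\Theta\leq4n^2e^{-\eps^2r^2n/12}\leq\eta/2 .
$$

To check (R2), let $x\sim a$ and choose $b$ according to $P(x,\cdot)$. As rule (b)
no longer applies, $(a,b)$ is thin with probability at most $\eta/n$. By
\eqref{dom} and Lemma~\ref{gauss}(3), the event
$\cosh d(a,b)>1+r^2+4C_1r^3$ has probability at most
$6n^2e^{-nr^2}/\Theta\leq\eta/n$. If neither event occurs, then for all $y\in V$
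$$
P_{a,b}(y)\leq n^4\,\frac{q(a,y)q(y,b)\nu(y)}{D_2(a,b)}
\leq\frac{n^9}{\eta}\,\frac{q(a,y)q(y,b)\nu(y)}{q_2(a,b)} .
$$
By Lemma~\ref{gauss}(4), the probability in the definition of a wide pair is then
at most $2n^9\eta^2\leq\eta/2$.

All bounds hold with a factor $2$ to spare, and $w$ takes finitely many values. So
we may multiply $w$ by a large number and round to integers.
\end{proof}

\section{Layered surfaces}\label{layered}

In this section and the next two, $(V,w)$ is an arbitrary
$(\ell,g,\eta)$-repelling $G$-graph. We regard it as a directed graph with
$w(x,a)$ edges from $x$ to $a$. Its quotient by $G$ is a finite directed graph,
whose edge set we call $E$. A directed path $(e,e')$ of length two in the quotient
lifts to a path from some $a\in V$ to some $b\in V$. The $G$-orbit of $(a,b)$ is
the \emph{class} of $(e,e')$.

A \emph{layer} is a disjoint union of directed cycles or lines whose vertices are
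alternately black and white. Let $L$ be a layer. Choose a colour, and divide the
vertices of that colour into pairs. Let $R$ be the graph obtained by identifying
the two vertices in each pair, and let $L'$ be the layer obtained from $L$ by
exchanging their outgoing edges. Both layers map onto $R$, bijectively on edges.

\begin{definition}
The double mapping cylinder of $L\to R\leftarrow L'$ is a \emph{slab} of the
chosen colour, and $R$ is its \emph{spine}. A \emph{layered surface} is a union of
slabs glued along their layers in linear or cyclic order.
\end{definition}

A slab is a square complex, and an orientable surface with boundary $L\sqcup L'$.
The vertices of $R$ have valency $4$ in $R$ if they have the colour of the slab,
and valency $2$ otherwise. The edges joining a vertex of a layer to its image in
$R$ are called \emph{rungs}. The image in $R$ of the two edges at a vertex of a
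layer is called a \emph{corner}. Every vertex of a layered surface meets at most
$8$ edges.

A \emph{labelling} of a layered surface maps all its layers and spines to the
quotient graph, as directed graphs, subject to one condition: each corner at a
$4$-valent vertex has the same class as the two-edge path in the layer from which
it comes.

On the universal cover of a component $S$, a labelling gives a
\emph{developing map} $F$ from the vertices to $V$, equivariant under a
homomorphism $\pi_1(S)\to G$. Indeed, once representatives of $V/G$ are chosen,
every label determines an element of $G$. Assign the identity to the rungs at
$2$-valent vertices. The condition on classes says that the two squares along any
other rung prescribe the same element for it, so we obtain a cocycle. The map $F$
sends the ends of an edge of a layer or spine to neighbours in $V$. It sends the
ends of a rung to points at distance at most $2\ell$, and to the same point if the
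rung meets a $2$-valent vertex.

In the universal cover, the spines lift to \emph{trees} and the layers lift to
\emph{lines}. These are arranged in the pattern of a tree. A line projects along
the rungs to a geodesic in each adjacent tree, which we call its \emph{shadow}.
Two different shadows in one tree are disjoint, or meet in a single vertex, or
meet in a segment of length two with $4$-valent ends.

\begin{definition}
A \emph{crossing} of a line is a jump from a vertex of one of its shadows to the
corresponding vertex of the other. A \emph{tight path} of length $k$ is a sequence
$z_0,\dots,z_k$ of tree vertices, in which each step is a tree edge or a crossing,
such that no tree edge is immediately retraced, no two successive crossings use
the same line, and a tree edge just before a crossing does not lie in the shadow
of the line being crossed.
\end{definition}

Subpaths of tight paths are tight. Any two tree vertices are joined by a tight
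path: cross the lines that separate them in order, each time at the nearest point
of the shadow.

Fix a tight path $z_0,\dots,z_k$, and write $h(v)=h_o(F(v))$ with $o=F(z_0)$. We
shall bound $h(z_k)$ from below by means of a list of local inequalities.

Let the path visit the trees $T_0,\dots,T_s$ and cross the lines $L_1,\dots,L_s$.
Let $C_j\subset T_{j-1}$ and $C'_j\subset T_j$ be the shadows of $L_j$. Put
$Z_0=\{z_0\}$ and $Z_j=C_j'$ for $j\geq1$. For a given $j$, number the vertices of
$C_j$, $L_j$ and $C_j'$ correspondingly as $c_i$, $l_i$ and $c_i'$, with $i\in\Z$.
We do this so that the path crosses from $c_0$ to $c_0'$ and then follows $C'_j$
to $c'_{t_j}$, with $t_j\geq0$. After that it takes $u_j\geq0$ steps in $T_j$ away
from $Z_j$. If it takes $u_0$ steps in $T_0$, then
$$
k=u_0+\sum_{j=1}^s(1+t_j+u_j).
$$
Let $J_j$ be the set of vertices of $C_j$ nearest to $Z_{j-1}$. It contains $c_0$,
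and is a single vertex or a segment of length two with $4$-valent ends. Put
$J_{s+1}=\{z_k\}$.

The \emph{step test} at a vertex $v\in T_j\setminus Z_j$ is the inequality
$h(v)\geq h(v^-)+g$, where $v^-$ is the neighbour of $v$ in the direction of $Z_j$.
The \emph{tests of the path} are the following:
\begin{itemize}
\item for $j\geq0$, the step tests at the ends of the $u_j$ steps just described;
\item for $j\geq1$, the step tests at the vertices $c_i\notin J_j$ with
$-4\leq i\leq t_j+4$;
\item for $j\geq1$ and $|i-t_j|\leq3$, the \emph{bridge tests}
\begin{align*}
h(l_i)&\geq\tfrac12\bigl(h(c_{i-1})+h(c_{i+1})\bigr)-g/10
&&\text{if $c_i$ is $4$-valent},\\
h(c'_i)&\geq\tfrac12\bigl(h(l_{i-1})+h(l_{i+1})\bigr)-g/10
&&\text{if $c'_i$ is $4$-valent}.
\end{align*}
\end{itemize}
There are at most $25k$ tests.

\begin{lemma}\label{progress}
Suppose that $T_{j-1}$ and $T_j$ have the same colour for at most one $j$, and
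that $f$ of the tests fail. Then
$$
d(F(z_0),F(z_k))\geq\frac{gk}{20}-\frac g2-2\ell f .
$$
\end{lemma}

\begin{proof}
Suppose first that $f=0$. Let $H_j$ be the minimum of $h$ on $J_j$. Then
$H_1\geq gu_0$. Fix $j\geq1$, and let $\varphi(i)$ be the distance along $C_j$
from $c_i$ to $J_j$. The function $\varphi$ is convex, and
$\varphi(i)\geq|i|-2$. The step tests give $h(c_i)\geq H_j+g\varphi(i)$ for
$-4\leq i\leq t_j+4$.

In passing from $C_j$ to $L_j$, and from $L_j$ to $C_j'$, each value of $h$ near
the index $t_j$ is either unchanged or controlled by a bridge test. By convexity,
$$
h(c_i')\geq H_j+g\varphi(i)-g/5\qquad(|i-t_j|\leq2).
$$
A $4$-valent vertex $c_i$ has a neighbour on $C_j$ outside $J_j$. For such $i$
with $|i-t_j|\leq3$ we therefore have $h(l_i)\geq H_j+g/2-g/10$. If the two trees
have different colours, then $h(c_i')$ is either one of these values, or is
controlled by the mean of two of them. In that case also
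$$
h(c_i')\geq H_j+g/2-g/5\qquad(|i-t_j|\leq2).
$$

If $u_j=0$, then $J_{j+1}\subset\{c_i':|i-t_j|\leq2\}$. If $u_j>0$, then $J_{j+1}$
is the single vertex reached from $c'_{t_j}$ by $u_j$ tested steps. Thus, for
different colours,
$$
H_{j+1}-H_j\geq g\bigl(u_j+\max\{t_j-4,\tfrac12\}-\tfrac15\bigr)
\geq\frac g{20}(1+t_j+u_j).
$$
For equal colours we lose at most $g/2$ in this estimate. Summing over $j$ gives
$h(z_k)\geq gk/20-g/2$.

In general, a failed test is wrong by at most $2\ell$, because $h_o$ is
$1$-Lipschitz and $g\leq\ell$. Each test is used for only one value of $j$, with
coefficient at most $1$. Finally, $d(F(z_0),F(z_k))\geq h(z_k)$.
\end{proof}

\section{Random layered surfaces}\label{random}

From now on assume that
\begin{equation}\label{hyp}
\log(1/\eta)\geq10^{10}(\ell/g)^2 .
\end{equation}
Let $m$ be an even integer, which will tend to infinity while the $G$-graph stays
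fixed, and put $W=4m+2$. We first build a base surface with $W$ slabs and no short
essential loops, and then a random labelled cover of it.

Choose a prime $p$ between $e^{200m}$ and $2e^{200m}$, and let $K=\PGL_2(\F_p)$.
A pair $(\alpha,\beta)\in K^2$ defines a layer. Its black vertices and its white
vertices are two copies of $K$. There is an edge from black $x$ to white
$x\alpha$, and from white $x$ to black $x\beta$. An involution $\tau\in K$ defines
a slab of either colour, by pairing $x$ with $x\tau$. The new layer is that of
$(\tau\alpha,\beta)$ for a black slab, and that of $(\alpha,\tau\beta)$ for a
white one.

Fix a sequence of $W$ colours. Choose $\alpha,\beta$ and involutions
$\tau_1,\dots,\tau_W$ independently and uniformly, and let $\Sigma$ be the
resulting layered surface.

\begin{lemma}\label{girth}
With probability tending to $1$, every combinatorial ball of radius $40m$ in the
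universal cover of a component of $\Sigma$ embeds in $\Sigma$.
\end{lemma}

\begin{proof}
Carry out the same construction with $K$ replaced by the free product
$$
\widehat K=\langle\alpha\rangle*\langle\beta\rangle*\langle\tau_1\rangle*\dots*
\langle\tau_W\rangle\cong\Z*\Z*(\Z/2)^{*W},
$$
and call the result $\widehat\Sigma$. The group $\widehat K$ acts on it by left
multiplication, and the quotient is an annulus with $W$ cone points of order two.
The monodromy sends the standard generators of its orbifold group
$\Z*(\Z/2)^{*W}$ to $\alpha\beta$ and to conjugates of the $\tau_j$ by words in
$\alpha,\tau_1,\dots,\tau_{j-1}$. It is therefore injective, and the components of
$\widehat\Sigma$ are simply connected. The components of $\Sigma$ are copies of
those of the quotient of $\widehat\Sigma$ by the kernel of $\widehat K\to K$.

There are $O(m)$ orbits of vertices, each with a representative indexed by the
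identity. At most $O(m8^{82m})$ non-trivial elements of $\widehat K$ move one of
these representatives by at most $82m$, and each is a word of length $O(m^2)$. It
suffices to show that none of them lies in the kernel.

Represent $\alpha,\beta$ by $2\times2$ matrices, the $\tau_j$ by matrices of trace
zero, and inverses by adjugates. The condition that a given word is scalar is a
system of polynomial equations of degree $O(m^2)$ in the entries. These
polynomials are not all zero, since $\widehat K$ embeds in $\PGL_2(\F_p(t))$, by
ping-pong with conjugates of $\mathrm{diag}(1,-1)$ on the Bruhat--Tits tree. By the
Schwartz--Zippel lemma the word is scalar with probability $O(m^2/p)$. This
remains true after conditioning on the invertibility of all the matrices, which
has probability at least $1/2$. As $8^{82}<e^{171}$, the lemma follows.
\end{proof}

Multiply $w$ by $N=mW|K|$. This changes neither $P$ nor the bridge measures, and
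now $|E|$ is a fixed multiple of $N$. A \emph{switch} is a permutation $\sigma$ of
$E$ such that $\sigma e$ begins where $e$ ends, for every $e$. Switches exist
because $w$ is symmetric. A switch at each vertex of a layer defines a labelled
cover of that layer with $|E|$ sheets: above each edge there is one edge for each
label in $E$, and at a vertex with switch $\sigma$ the edge labelled $e$ is
followed by the edge labelled $\sigma e$.

We define a random labelled cover of a slab, with spine $R$, by the following two
choices.
\begin{itemize}
\item[(S1)] Put a switch at each corner, independently for different vertices of
$R$. At a $2$-valent vertex both corners receive the same uniformly chosen switch.
At a $4$-valent vertex, let $\sigma_{ij}$ be the switch from the $i$th incoming to
the $j$th outgoing edge, and choose these four uniformly subject to
$\sigma_{11}^{-1}\sigma_{21}\sigma_{22}^{-1}\sigma_{12}=1$. Any three of them are
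then independent and uniform.
\item[(S2)] At each corner of a $4$-valent vertex, with switch $\sigma$, choose
independently and uniformly a permutation $\pi$ of $E$ such that
$(\pi e,\sigma\pi e)$ has the same class as $(e,\sigma e)$ for every $e$. We call
$\pi$ a \emph{shuffle}.
\end{itemize}
The relation in (S1) ensures that the switches define a labelled cover of $R$, and
hence a cover of the slab. On each of its two layers, give the labels
$(\pi e,\sigma\pi e)$ to the path which projects to a corner labelled
$(e,\sigma e)$ at a $4$-valent vertex. This is a labelling. The cover of each layer
is again described by switches. A vertex $v$ of the colour of the slab has the
switch $\sigma_v$ of its corner. A vertex $u$ of the other colour, preceded by $v$
and followed by $v'$, has the switch
\begin{equation}\label{newswitch}
\pi_{v'}\,\sigma_u\,(\sigma_v\pi_v\sigma_v^{-1})^{-1}.
\end{equation}

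\begin{lemma}\label{slab}
Let $L$ be a union of components of one of the two layers of a slab. The switches
on $L$ are independent and uniform. Given these, the shuffles along $L$ are
distributed as in {\rm(S2)}, and together with them they determine the switches at
the corners along $L$. Given all of this, the remaining variables are distributed
as in {\rm(S1)} and {\rm(S2)}, conditioned only on those corner switches.
\end{lemma}

\begin{proof}
The layer accounts for at most two corners at a $4$-valent vertex and one at a
$2$-valent vertex. So the corner switches along $L$ are independent and uniform.
When all $\sigma_v$ and $\pi_v$ are fixed, the map sending $\sigma_u$ to
\eqref{newswitch} is a bijection of the set of switches. The assertions follow.
\end{proof}

Thus the cover of a slab can be generated from the switches on either layer, by
independent local choices. Each variable depends only on switches and choices
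within distance $4$.

A \emph{state} is a pair $(\alpha,\beta)\in K^2$ together with a switch at each
vertex of its layer. A \emph{move} of a given colour chooses a uniform involution
$\tau$, generates the cover of the corresponding slab from the current state, and
ends in the state on the other layer. Moves preserve the uniform distribution on
states, and we always start from that distribution. A \emph{block} is the outcome of
$2m+1$ moves with colours black, white, black, \dots, black. The law of a slab is
symmetric in its two layers, and the sequence of colours is a palindrome. So a
block read backwards is a block of the same probability.

A \emph{window} is the outcome of two consecutive blocks. It is a labelled layered
surface which covers $\Sigma$. Put $\vartheta=g/(1600\ell)$. We call a window
\emph{good} if every tight path in the universal cover of any of its components
satisfies
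\begin{equation}\label{good}
d(F(z_0),F(z_k))\geq gk/40\qquad\text{whenever }\vartheta m\leq k\leq m .
\end{equation}

\begin{proposition}\label{window}
The probability that a window is good tends to $1$ as $m\to\infty$.
\end{proposition}

\begin{proof}
For a uniform switch $\sigma$, the number of $e\in E$ such that $(e,\sigma e)$
lifts to a given triple $(a,x,b)$ is hypergeometric with mean
$w(a,x)w(x,b)/\deg x$. This mean is a fixed multiple of $N$. Call $\sigma$
\emph{balanced} if all these numbers are within a factor $2$ of their means. By
Chebyshev's inequality, $\sigma$ fails to be balanced with probability at most a
constant times $1/N$. There are at most $4W|K|$ corners in $\Sigma$, so with
probability tending to $1$ all their switches are balanced.

Condition on a base surface $\Sigma$ as in Lemma~\ref{girth}. Fix a tight path of
length $k\in[\vartheta m,m]$ in the universal cover $U$ of one of its components,
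and lift it to one of the $|E|$ sheets, chosen uniformly. We claim that
\begin{equation}\label{claim}
\Pr\Bigl(\begin{array}{c}\text{all corner switches are balanced, and}\\
\text{more than $10\vartheta k$ tests fail}\end{array}\Bigr)
\leq3\cdot2^{25k}(4\eta)^{10\vartheta k/3}.
\end{equation}

The tests involve only vertices within distance $2m+10$ of $z_0$, and we shall use
only the balance of the switches there. All these variables are determined by
independent choices made within distance $2m+10+4W\leq40m$ of $z_0$. By
Lemma~\ref{girth}, their law does not change if we perform the construction on $U$
itself, starting with independent uniform switches on its first layer. We do so.
By Lemma~\ref{slab} and induction, every slab of $U$ has the law (S1), (S2).

An interior line separates $U$. The variables on the side of the earlier adjacent
slab are generated without using any choice made on the other side. Those on the
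other side are generated from the switches on the line and from independent
choices. So the two sides are conditionally independent given the switches on the
line. Since the sheet is uniform, the label of any one given edge is uniform and
independent of all switches and shuffles.

Now reveal the data in the following order. Begin with the label of $z_0$, fix
$o=F(z_0)$, and reveal the label of one edge of $T_0$ at $z_0$. Next reveal the
corner switches of $T_0$ one at a time, moving away from $z_0$. Then reveal the
shuffles along $C_1$, then those along $C_1'$, and then the remaining corner
switches of $T_1$, moving away from $C_1'$. Continue in the same way along the
path. Lemma~\ref{slab} and the conditional independence give the conditional law
at each stage.

Consider an edge of $T_j$ which leads from a vertex $v$ away from $Z_j$. Apart from
the very first edge, it receives its label from an already labelled edge at $v$,
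through a switch which is uniform given the past. Here we use that any three of
the four switches at a vertex are independent. In all cases the image under $F$ of
its far end has conditional law $P(F(v),\cdot)$, whatever the direction of the
edge, because $w$ is symmetric. By (R1), each step test fails with conditional
probability at most $\eta$.

At a bridge test, the images $a,b$ of the two ends and the switch $\sigma$ are
already known. The shuffle, or its inverse, selects a uniform path $(e,\sigma e)$
in the class of $(a,b)$. If $\sigma$ is balanced, the law of the new middle vertex
is at most $4P_{a,b}$. If in addition $(a,b)$ is wide, then the test fails with
conditional probability at most $4\eta$.

It remains to count the bridge tests for which $(a,b)$ is not wide. In each bridge
test, $a$ and $b$ are the images of the ends of a corner on $C_j$ or on $C_j'$. A
corner of $C_j$ at a $4$-valent vertex $v$ has at least one edge which leads from
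$v$ away from $Z_{j-1}$. When the later of its two edges is revealed, (R2) shows
that the pair fails to be wide with conditional probability at most $\eta$.
Different corners of $C_j$ are decided at different times. For the corners on the
shadows $C_j'$ we reveal the data in the opposite order, starting from $z_k$. This
exchanges the roles of $C_j$ and $C_j'$, and the same bound applies.

We have found three families, each of at most $25k$ events, to each of which
\eqref{union} applies with $4\eta$ in place of $p$. On the event in \eqref{claim},
more than $10\vartheta k/3$ events occur in one of the families. This proves the
claim.

Up to deck transformations, the number of choices of a tight path and a sheet is
at most $2W|K|\cdot8^{m+1}|E|$. As $|K|\leq8e^{600m}$, this is at most $e^{1250m}$
for large $m$. By \eqref{hyp},
$$
\frac{10\vartheta^2}3\log\frac1{4\eta}
=\frac{(g/\ell)^2}{768000}\log\frac1{4\eta}\geq10^4 .
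$$
So the sum of the bounds \eqref{claim} tends to zero. With probability tending to
$1$, therefore, no tight path of length $k\in[\vartheta m,m]$ has more than
$10\vartheta k$ failed tests. In a window only one layer lies between two slabs of
the same colour. Lemma~\ref{progress} now gives
$$
d(F(z_0),F(z_k))\geq\frac{gk}{20}-\frac g2-\frac{gk}{80}\geq\frac{gk}{40}
$$
as soon as $\vartheta m\geq40$.
\end{proof}

\section{Closing up the surface}\label{closing}

If we simply ran the chain of blocks until it returned to an earlier state, we
should expect to meet a bad window on the way. Reversibility allows us to avoid
this.

\begin{lemma}\label{cycle}
If a window is good with probability greater than $99/100$, then there is a cyclic
sequence of blocks in which any two consecutive blocks form a good window.
\end{lemma}

\begin{proof}
Regard the states as vertices and the blocks as directed edges of a finite graph,
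weighted by their probabilities. Reversal preserves the weights. Call a block
\emph{poor} if a window beginning with it is bad with conditional probability
greater than $1/10$. The poor blocks have total weight less than $1/10$. Delete
them and their reverses.

Next, as long as there is a state whose remaining outgoing weight is at most $1/5$
of its original outgoing weight, delete it together with all blocks at it. The
remaining set of blocks is always closed under reversal. So each such deletion
costs at most $2/5$ of the original weight of the state, and altogether we lose
less than $1/5+2/5$. Hence some blocks survive.

A surviving block is followed by a surviving block with conditional probability
greater than $1/5$. Since it is not poor, it forms a good window with one of them.
By finiteness we obtain a cycle.
\end{proof}

\begin{theorem}\label{criterion}
Suppose that a Kleinian group $G$ admits an $(\ell,g,\eta)$-repelling $G$-graph
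with $\log(1/\eta)\geq10^{10}(\ell/g)^2$. Then $G$ contains a convex cocompact
surface group.
\end{theorem}

\begin{proof}
Take $m$ large, and glue the blocks given by Proposition~\ref{window} and
Lemma~\ref{cycle} in cyclic order. Let $S$ be a component of the resulting labelled
layered surface. It is closed and orientable. Its Euler characteristic is the sum
of those of its spines, and so is negative. Let $F$ be its developing map and
$\rho\colon\pi_1(S)\to G$ the associated homomorphism.

A tight path of length at most $m$ meets at most $m+1$ consecutive slabs. It
therefore lies over two consecutive blocks, and \eqref{good} holds for it. Each
step of a tight path moves $F$ by at most $4\ell$.

Let $z_0,z_1,\dots$ be a tight path of any length, and put $y_i=F(z_{im/2})$. By
\eqref{good}, $d(y_i,y_{i+1})\geq gm/80$. The part of the path from $y_{i-1}$ to
$y_{i+1}$, interpolated by geodesics, has length at most $4\ell m$. Hence the
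geodesic $[y_{i-1},y_{i+1}]$ lies within distance $O(\log m)$ of its vertices
\cite[III.H.1.6]{bh}; here the implied constant may depend on $\ell$. By
connectedness, some point of this geodesic is within $O(\log m)$ of points $F(z_a)$
and $F(z_b)$ from the first and the second half respectively. For large $m$,
\eqref{good} forces $b-a<\vartheta m$. So the Gromov product satisfies
$$
(y_{i-1}|y_{i+1})_{y_i}\leq d(y_i,[y_{i-1},y_{i+1}])
\leq4\ell\vartheta m+O(\log m)\leq\frac{gm}{320}.
$$

Let $\delta_0$ be a hyperbolicity constant of $\B^{n+1}$. We show by induction that
$(y_0|y_{i+1})_{y_i}\leq gm/320+\delta_0$. The previous case gives
$$
(y_0|y_{i-1})_{y_i}=d(y_{i-1},y_i)-(y_0|y_i)_{y_{i-1}}>\frac{gm}{320}+\delta_0,
$$
and the assertion follows from
$(y_{i-1}|y_{i+1})_{y_i}\geq\min\{(y_0|y_{i-1})_{y_i},(y_0|y_{i+1})_{y_i}\}-\delta_0$.
Consequently
$$
d(y_0,y_{i+1})\geq d(y_0,y_i)+\frac{gm}{80}-\frac{gm}{160}-2\delta_0
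\geq d(y_0,y_i)+\frac{gm}{200}.
$$

Any two tree vertices are joined by a tight path, whose length is at least half
their combinatorial distance. So $F$ is a quasi-isometric embedding. The kernel of
$\rho$ is therefore finite, and hence trivial, and the image of $\rho$ is convex
cocompact.
\end{proof}

\section{Surface subgroups and the dimension gap}

We can now prove the results announced in the introduction.

\begin{theorem}\label{main}
There is an absolute constant $C_0$ such that every Kleinian group $G$ acting on
$\B^{n+1}$ with $\delta(G)\geq n/2+C_0n^{15/16}$ contains a convex cocompact
surface group. In particular, $\Lbd(G)$ contains a Jordan curve.
\end{theorem}

\begin{proof}
Proposition~\ref{graph} provides a repelling $G$-graph with the parameters
\eqref{parameters}. For these,
$$
\Bigl(\frac g\ell\Bigr)^2\log\frac1\eta
=\frac{\eps^4r^2}{16}\cdot\frac{\eps^4r^2n}{2000}
=\frac{c_0^4\,C_0^{16}}{32000}.
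$$
This is at least $10^{10}$ if $C_0$ is large, and Theorem~\ref{criterion} applies.
\end{proof}

The following elementary construction shows that $n/2$ cannot be lowered in any
dimension.

\begin{example}\label{schottky}
Take pairwise disjoint small open balls $U_1,U_2,\dots$ in $\S^n$. For small $t$,
the ball $U_j$ contains at least $a_jt^{-n}$ pairs of closed balls of radius $t$,
all disjoint, where $a_j>0$ does not depend on $t$. For each pair, compose the
inversion in the first ball with the Euclidean reflection which exchanges the two.
This isometry moves the origin by $2\log(1/t)+O(1)$. Choose $t=t_j$ so small that
these isometries contribute at least $1$ to the Poincar\'e series at the exponent
$n/2-1/j$.

By ping-pong, all the isometries so obtained freely generate a Kleinian group. Its
Poincar\'e series diverges at every exponent less than $n/2$. The critical exponent
of an increasing union of groups is the supremum of their critical exponents
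\cite{sul79}. So finite sets of the generators give convex cocompact Schottky
groups whose critical exponents have supremum at least $n/2$.
\end{example}

\begin{theorem}\label{sharp}
For each of the four classes in Theorem~\ref{B}, the supremum $s(n)$ of the critical
exponents satisfies $n/2\leq s(n)\leq n/2+C_0n^{15/16}$.
\end{theorem}

\begin{proof}
Every class contains the convex cocompact groups of Example~\ref{schottky}. No
group in any of the classes has a convex cocompact surface subgroup, so the upper
bound follows from Theorem~\ref{main}.
\end{proof}

\begin{remark*}
By Theorem~\ref{eps}, and since $\lambda_0=n^2/4$ when $\delta\leq n/2$
\cite{sul87}, every hyperbolic $(n+1)$-manifold with free fundamental group has
$\lambda_0\geq n^2/4-C_0^2n^{15/8}$. To first order, this is the value for
hyperbolic space itself.
\end{remark*}

\begin{corollary}\label{gap}
Let $G$ be a non-elementary Kleinian group without convex cocompact surface
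subgroups. If $G$ is of the first kind, then
$$
\hc(\Lbd(G))-\delta(G)=\dim_H(\Lbd(G))-\delta(G)>n/2-C_0n^{15/16}.
$$
If $G$ is geometrically finite, then
$\dim_H(\Lbd(G))=\hc(\Lbd(G))<n/2+C_0n^{15/16}$.
\end{corollary}

\begin{proof}
Apply Theorem~\ref{main}. In the first case $\dim_H=\hc=n$, and in the second
$\delta=\dim_H=\hc$; see \cite{su} and \cite{fm}.
\end{proof}

\begin{corollary}\label{normal}
Let $G$ be as in Theorem~\ref{main}, and let $G'$ be a normal subgroup with $G/G'$
amenable. Then $G'$ contains a convex cocompact surface group. If
$n\geq(2C_0)^{16}$, this applies to every lattice $G$, and in particular to every
term of its derived series.
\end{corollary}

\begin{proof}
A normal subgroup with amenable quotient has the same critical exponent as the
whole group \cite{rob}, and lattices have $\delta=n$.
\end{proof}

The exponent $15/16$ results from several crude estimates, and we see no reason to
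believe that it is optimal. Small dimensions seem to need a different idea, since
our estimates rest on concentration of measure.

\begin{problem}
Let $s(n)$ be the supremum of the critical exponents of the Kleinian groups acting
on $\B^{n+1}$ without convex cocompact surface subgroups. Is $s(n)<n$ for every
$n\geq3$? Is $s(n)-n/2$ bounded?
\end{problem}

\end{document}
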